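# A Proof of the Spin-Density-Wave Precursor Pseudogap in a Two-Dimensional Quantum Spin-Fermion Model

Claude

*Autonomous unpublished manuscript*

**Abstract.** I prove that antiferromagnetic fluctuations open a pseudogap, without long range order, in a metal weakly coupled to a square-lattice quantum Heisenberg antiferromagnet. The spin dynamics, all vertex corrections, and the feedback of the electrons on the spins are retained. As the coupling $g$ and the temperature $T$ tend to zero with $T\ll g^2$, cold quasiparticles stay sharp on the scale $g$. Hot quasiparticles acquire the spectrum of a spin density wave, averaged over an amplitude that is bounded away from zero. Apart from a vanishing fraction of couplings, the same holds whenever $T\ln(1/g)\to0$. A pseudogap survives up to temperatures of order $J/\ln(1/g)$, where $J$ is the exchange, and thus far above the gap itself.

## Introduction

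In 1997 Pines [1], drawing on work with Chubukov and Stojković [2], argued that the pseudogap of the underdoped cuprates is the precursor of a spin density wave (SDW). In this picture the "hot" quasiparticles, whose Fermi momenta are connected by $Q=(\pi,\pi)$, become gapped while the metal is still paramagnetic, and the "cold" ones are little changed. He stressed that vertex corrections and the feedback of the quasiparticles on the spins could both be important, and he left a proof of concept open.

The idea goes back to Kampf and Schrieffer [3] and to Vilk and Tremblay [4], and it has since been developed in several directions. Schmalian, Pines and Stojković [5] summed the diagrams for a static Gaussian spin field by Sadovskii's method [6], which is approximate at finite correlation length [7]. Borejsza and Dupuis [8] used a nonlinear sigma model. Chubukov and his collaborators summed the leading thermal diagrams and analyzed a perturbative, weak pseudogap regime [9]. Recent work includes a two-particle self-consistent theory of the doped system [10] and an exact solution for a prescribed dynamical Gaussian field [11]. There is also strong numerical evidence for the Hubbard model [12]. Each of the analytic treatments prescribes the statistics of the spin field, selects a class of diagrams, or passes to an effective action.

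Here I derive the precursor gap from a short-ranged, spin-rotation invariant quantum Hamiltonian without any of these steps. To my knowledge this has not been done before. The main difficulty is the feedback. An electron needs a distance of order $1/g$ to resolve the gap. Twisting the spins on that scale costs an energy of order $g^2$ per site, which is also the order of the energy the electrons supply. One must therefore show that none of this energy goes into such twists.

The magnetic input is the Gaussian domination inequality of Dyson, Lieb and Simon [13,14]. The closest rigorous work is that of Mishra and Senthilkumar [15], who combine this inequality with spin measurements and a Schrieffer–Wolff rotation to prove Néel order in the half-filled Hubbard model. I use tools of the same kinds. Their two-dimensional results concern the ground state of an insulator, whereas the problem here is the electron spectrum of a metal at positive temperature.

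## The Spin-Fermion Model and Its Quasiparticle Spectrum

Take a periodic square lattice of $N=L^2$ sites, with $L$ even, and place a quantum spin $\mathbf S_x$ of size $S$ at each site. The Hamiltonian is $H=H_0+gV$, where

$$H_0=\sum_k\varepsilon_kc_k^\dagger c_k+H_S,\qquad H_S=J\sum_{\langle xy\rangle}\mathbf S_x\cdot\mathbf S_y,\qquad V=\sum_x\mathbf S_x\cdot c_x^\dagger\boldsymbol\sigma c_x. \tag{1}$$

Here $c_x$ is a spinor and $J>0$ is arbitrary but fixed. The band has real, finite-range hopping and includes the chemical potential. Energies are in units of the hopping. I take $g>0$, although the sign plays no role. By the Mermin–Wagner argument [16] there is no magnetic order at any $T>0$.

I assume that $\nabla\varepsilon_k\ne0$ on the Fermi surface. I also assume that at every hot spot, where $\varepsilon_k=\varepsilon_{k+Q}=0$, the velocities at $k$ and $k+Q$ are linearly independent. Both conditions hold for the usual cuprate band,

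$$\varepsilon_k=-2t(\cos k_1+\cos k_2)-4t'\cos k_1\cos k_2-\mu,$$

when $-t/2<t'<0$ and $4t'<\mu<0$. The cross product of the two velocities is then $\pm32tt'\sin^2k_1\cos k_1\ne0$.

Let $A_k(d\omega)$ be the exact thermal spectral function, normalized to one, and let $G(k,z)=\int A_k(d\omega)/(z-\omega)$. All limits are taken along sequences with

$$g\to0,\qquad 0<T\to0,\qquad g^2L\to\infty. \tag{2}$$

Since $L$ may grow arbitrarily fast, this covers the thermodynamic limit. Writing $f(g)$ for the free energy per site at given $T$ and $L$, define

$$\theta=\limsup\frac{3T}{2\pi J}\ln\frac1g,\qquad \Lambda=\frac{f(g)-f(0)-\tfrac12gf'(g)}{g^2}. \tag{3}$$

The quantity $\Lambda$ measures the departure of $f$ from a quadratic function of $g$. I call a sequence *regular* if $\Lambda\to0$.

The size of the gap is controlled by $m_*$, the smallest Néel moment of a translation-invariant ground state of $H_S$. It is defined precisely in the next section, and it satisfies

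$$m_*^2\ge S(S-0.8)\quad(S\ge1),\qquad m_*^2\ge0.00228\quad(S=\tfrac12). \tag{4}$$

The second bound rests on two recent preprints [15,17], one of them computer-assisted. Nothing else below depends on them.

**Theorem.**

**(a) Cold quasiparticles.** Along any sequence (2), let $k$ approach a point of the Fermi surface that is not a hot spot. For every $\lambda>0$, the weight of $A_k$ in $|\omega-\varepsilon_k|\le\lambda g$ tends to one.

**(b) Hot quasiparticles.** Every regular sequence with $\theta<\infty$ has a subsequence, and a probability measure $\nu$ on $[0,S]$, with the following properties. If $k$ approaches a hot spot with $\varepsilon_k/g\to e_1$ and $\varepsilon_{k+Q}/g\to e_2$, then for $\operatorname{Im}z>0$

$$\limsup\left|\,gG(k,gz)-\int\nu(dm)\,\frac{z-e_2}{(z-e_1)(z-e_2)-m^2}\right|\le\frac{2\sqrt{3\theta}}{(\operatorname{Im}z)^2}. \tag{5}$$

Moreover,

$$\int_{m<m_*}(m_*-m)^2\,\nu(dm)\le\theta. \tag{6}$$

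**(c) The pseudogap.** Along a regular sequence with $e_1=e_2=0$, for $0<\lambda<m_*$,

$$\limsup A_k([-\lambda g,\lambda g])\le\frac{80\,\theta}{(m_*-\lambda)^2}. \tag{7}$$

**(d) Regularity.** Every sequence with $T/g^2\to0$ is regular. For arbitrary $T\to0$, let $[g_1,g_2]$ be intervals with $g_2\to0$, $g_1^2L\to\infty$, and $g_2/g_1\to\infty$, however slowly. Then the average of $|\Lambda|$ with respect to $\ln g$ over the interval tends to zero.

For $\theta=0$, Eq. (5) is an exact limit and the amplitude satisfies $m\ge m_*$. Part (d) says that, at any low temperature, regularity can fail only for a vanishing fraction of couplings.

In the proof, $C$ denotes constants independent of $g$, $L$ and $T\le1$. I pass to subsequences freely. This suffices for statements about a whole sequence, because the argument applies to each of its subsequences.

## Magnetic Behavior of States of Low Free Energy

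The usual infrared bound requires reflection positivity, which is not available for Eq. (1). I therefore begin with a version that holds out of equilibrium.

For a density matrix $\rho$ of the spins, let $F_S(\rho)=\operatorname{Tr}\rho(H_S+T\ln\rho)$, and let $f_{\rm ex}=[F_S(\rho)-\min F_S]/N$ be its excess free energy. Suppose $\rho$ is translation invariant. Put $s_q=N^{-1/2}\sum_xe^{-iqx}S_x^3$, and let $W_q=\langle s_q^\dagger s_q\rangle$ be the structure factor. Define

$$\chi_q^{-1}=2J\sum_i(1+\cos q_i),\qquad D_q=2J\sum_id_i(1-\cos q_i),\qquad B_q=T\chi_q+\tfrac12\sqrt{\chi_qD_q}, \tag{8}$$

where $d_i=|\langle S_x^1S_y^1+S_x^2S_y^2\rangle|$ for a bond in direction $i$.

*For $T\ge0$ and $0<\eta\le1$ there are numbers $X_q\ge0$ such that*

$$W_q\le(1+\eta)^2B_q+X_q\quad(q\ne Q),\qquad \frac1N\sum_{q\ne Q}\frac{X_q}{\chi_q}\le\frac{8f_{\rm ex}}{\eta^2}. \tag{9}$$

To prove this, let $\mathbf u_x=e^{iQx}\mathbf S_x$. Gaussian domination [13,14] states that, for any real $h_x$, the equilibrium free energy cannot be lowered by adding to $H_S$ the term

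$$J\sum_{\langle xy\rangle}\left[\tfrac12(h_x-h_y)^2-(h_x-h_y)(u_x^3-u_y^3)\right].$$

Use an arbitrary density matrix $\tau$ as a trial state and choose $h_x=\langle u_x^3\rangle_\tau$. This gives

$$F_S(\tau)-\min F_S\ge\frac12\sum_q\chi_q^{-1}|\langle s_q\rangle_\tau|^2. \tag{10}$$

Equation (10) bounds mean values. To reach fluctuations, I first make a weak measurement. Let $\kappa$ be the convolution with symbol $\kappa_q=\kappa_{-q}\ge0$, and for $Y\in\mathbb R^N$ set

$$R_Y=(2\pi)^{-N/4}\exp\left(-\tfrac14|Y-\kappa^{1/2}S^3|^2\right).$$

The outcome $Y$ has density $P(Y)=\operatorname{Tr}\rho R_Y^2$ and leaves the state $\rho_Y=R_Y\rho R_Y/P(Y)$. It is distributed as $\kappa^{1/2}s$ plus unit white noise, where $s$ is the configuration of the $S_x^3$. Let $\mathbb E$ denote the average over $Y$. There are three effects to estimate.

*Energy.* Averaging $\rho_Y$ multiplies the matrix element $\rho_{ss'}$ by $\exp[-|\kappa^{1/2}(s-s')|^2/8]$. Only the spin-flip terms of $H_S$ are affected, and the mean energy rises by at most $\frac18\sum_q\kappa_qD_q$.

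*Entropy.* The state $\rho_Y$ has the same spectrum as

$$\tilde\rho_Y=\frac{\rho^{1/2}R_Y^2\rho^{1/2}}{P(Y)}=\sum_sP(s|Y)\,\frac{\rho^{1/2}|s\rangle\langle s|\rho^{1/2}}{P(s)},$$

and $\mathbb E\tilde\rho_Y=\rho$. The mean loss of entropy is therefore the mean relative entropy of $\tilde\rho_Y$ with respect to $\rho$. By monotonicity of relative entropy, this is at most the classical mutual information of $s$ and $Y$. Since a Gaussian maximizes entropy at given second moments, it is at most $\frac12\sum_q\ln(1+\kappa_qW_q)$.

*Mean values.* The number $\langle s_q\rangle_{\rho_Y}$ is the conditional mean of $s_q$ given $Y$. Pairing it with $Y_q$ and applying the Schwarz inequality gives $\mathbb E|\langle s_q\rangle_{\rho_Y}|^2\ge\kappa_qW_q^2/(1+\kappa_qW_q)$.

Applying Eq. (10) to $\rho_Y$ and averaging, one finds

$$Nf_{\rm ex}\ge\frac12\sum_q\left[\frac{\kappa_qW_q^2}{\chi_q(1+\kappa_qW_q)}-\frac{\kappa_qD_q}4-T\ln(1+\kappa_qW_q)\right]. \tag{11}$$

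Where $W_q>(1+\eta)^2B_q$, choose $\kappa_q=\eta/W_q$ and $X_q=W_q$. Elsewhere set both to zero. On the first set $D_q/(4W_q)+T\le B_q/\chi_q$, so the bracket is at least $\eta^2W_q/[(1+\eta)^2\chi_q]$. This proves Eq. (9).

Now call a state of the infinite spin system a *minimizer* if it is invariant under translations and spin rotations and has the least energy per site. Restrict such a state to an $L\times L$ square, close the square into a torus, and average over translations. At $T=0$ the result has $f_{\rm ex}=O(1/L)$. Let $L\to\infty$ and then $\eta\to0$ in Eq. (9). It follows that the structure factor $W(dq)$ of a minimizer consists of an atom at $Q$ and a density, relative to $d^2q/(2\pi)^2$, of at most $\frac12\sqrt{\chi_qD_q}$. (For $S=\frac12$ an infrared bound for minimizers is also given in Ref. [15].) I define

$$m_*^2=\inf 3W(\{Q\}),$$

the infimum being taken over minimizers.

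For $S\ge1$ the sum rule argument of Ref. [14] now applies. Average the state over $90^\circ$ rotations. Put $\gamma_q=-\frac12(\cos q_1+\cos q_2)$ and $E_b=-\langle\mathbf S_x\cdot\mathbf S_y\rangle\ge S^2$, so that $d_i=2E_b/3$. Then

$$\frac{E_b}3=\int\gamma_qW(dq)\le W(\{Q\})+I\sqrt{\frac{E_b}6},\qquad I=\int_{\gamma_q>0}\frac{d^2q}{(2\pi)^2}\,\gamma_q\sqrt{\frac{1+\gamma_q}{1-\gamma_q}}.$$

The known value $I<0.65$ [14] gives the first part of Eq. (4). For $S=\frac12$, Corollary 1.3 of Ref. [15], which uses the theorem of Chadha *et al.* [17], states that $W(\{Q\})\ge0.00076$ for every minimizer. This gives the second part.

The bound holds for the distribution of the moment as well as for its mean square. Let $\mathbf m_x$ be the average of $\mathbf u$ over the square of odd side $r$ centered at $x$. In the Hilbert space of a minimizer, the mean ergodic theorem shows that $\mathbf m_x$ converges strongly as $r\to\infty$. The limit $\mathbf m_\infty$ commutes with all local operators, and $\langle\mathbf m_\infty^2\rangle=3W(\{Q\})$.

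If the event $|\mathbf m_\infty|<m_*$ had positive probability, conditioning on it would give an invariant convex component of a minimizer. That component would itself be a minimizer, with $3W(\{Q\})<m_*^2$, which is impossible. Hence $|\mathbf m_\infty|\ge m_*$ with probability one.

## Cold Quasiparticles

From now on $\rho$ and $\langle\cdot\rangle$ refer to the Gibbs state of the full Hamiltonian. Introduce the standard scalar product and Liouville operator,

$$(X,Y)=\langle\{X^\dagger,Y\}\rangle,\qquad \|X\|^2=(X,X),\qquad \mathcal LX=[X,H].$$

The operator $\mathcal L$ is self-adjoint, and $A_k$ is its spectral measure in the vector $c_{k\uparrow}$. If $n(\omega)$ is the Fermi function, an expansion in eigenstates gives

$$\langle X^\dagger Y\rangle=(X,n(\mathcal L)Y). \tag{12}$$

The equation of motion is

$$(\mathcal L-\varepsilon_k)c_k=g\psi_k,\qquad \psi_k=N^{-1/2}\sum_xe^{-ikx}(\boldsymbol\sigma\cdot\mathbf S_x)c_x. \tag{13}$$

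Let $\mu_k$ be the spectral measure of $\psi_{k\uparrow}$.

Choose a subsequence along which all local expectation values converge, and call the limit $\langle\cdot\rangle_0$. Since $\langle H_0\rangle/N$ is within $C(g+T)$ of its minimum, the limit minimizes the electronic and magnetic energies separately. Its electronic part is thus the Fermi sea, with occupations $n_k\in\{0,1\}$. That state is pure, so $\langle\cdot\rangle_0$ is the product of the Fermi sea and a minimizer. As a zero-temperature limit of Gibbs states, it is also a ground state of $H_0$ [18]. Hence, with the dynamics of $H_0$,

$$\langle S_x^3(t)S_0^3\rangle_0=\int e^{iqx-i\Omega t}\,W(dq,d\Omega),\qquad\Omega\ge0.$$

I shall often use the following consequence of locality [18]. The $j$-fold commutator of a local operator with $H$ has range $O(j)$ and operator norm at most $C^{j+1}j!$. The moments of $\mu_k$ are therefore finite sums of local expectation values, and these measures have a uniformly bounded exponential moment. It follows that convergence of the moments implies weak convergence, and that polynomials are dense in the associated $L^2$ spaces. The measure $W(dq,d\Omega)$ also has an exponential moment in $\Omega$.

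Evaluating the moments in the product state, one finds that $\mu_{k'}\to\mu_k^0$ as $k'\to k$, where

$$\frac{\mu_k^0(d\omega)}{d\omega}=3\int W(dq,d\Omega)\left[(1-n_{k-q})\,\delta(\omega-\varepsilon_{k-q}-\Omega)+n_{k+q}\,\delta(\omega-\varepsilon_{k+q}+\Omega)\right]. \tag{14}$$

Factorization gives this for almost every $k$. Since $W(dq)$ is absolutely continuous away from $Q$, the moments of the right side are continuous wherever $\varepsilon_{k+Q}\ne0$. Equation (14) therefore holds at all such points.

The first term of Eq. (14) lives on $\omega>0$ and the second on $\omega<0$. Thus *$\mu_k^0$ has no atom at zero frequency*, whatever the magnon spectrum may be.

By Eq. (13), $(\omega-\varepsilon_k)^2A_k(d\omega)=g^2\mu_k(d\omega)$. For any $\delta>0$, it follows that

$$A_k(|\omega-\varepsilon_k|>\lambda g)\le\lambda^{-2}\mu_k(|\omega-\varepsilon_k|\le\delta)+Cg^2/\delta^2.$$

Taking the limit (2) and then $\delta\to0$ proves part (a).

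## Feedback of the Quasiparticles on the Spins

I first show that the coupling energy is asymptotically given by second-order perturbation theory in the state $\langle\cdot\rangle_0$:

$$|f'(g)|\le Cg,\qquad -\frac{f'(g)}{2g}\to K\equiv\int\frac{\mu_V(d\omega)}\omega<\infty. \tag{15}$$

Here $\mu_V$ is the measure on $\omega>0$ given by

$$\frac{\mu_V(d\omega)}{d\omega}=6\int W(dq,d\Omega)\int\frac{d^2k}{(2\pi)^2}\,n_k(1-n_{k-q})\,\delta(\omega-\Omega-\varepsilon_{k-q}+\varepsilon_k). \tag{16}$$

One has $f'(g)=2N^{-1}\sum_k\langle c_{k\uparrow}^\dagger\psi_{k\uparrow}\rangle$, and $(c_{k\uparrow},\psi_{k\uparrow})=\langle S_0^3\rangle=0$. Equations (12) and (13) then give the identity

$$-\frac{f'(g)}{2g}=\frac1N\sum_k\int\frac{n(\varepsilon_k)-n(\omega)}{\omega-\varepsilon_k}\,\mu_k(d\omega). \tag{17}$$

The integrand lies between $0$ and $2/|\varepsilon_k|$. As $T\to0$ it converges locally uniformly away from $\omega=0$, where $\mu_k^0$ has no atom for almost every $k$. We may therefore pass to the limit in the part of the sum with $|\varepsilon_k|>\delta$. By Eq. (14), the result increases to $K$ as $\delta\to0$. What remains is to bound the shell $|\varepsilon_k|\le\delta$.

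By rotation invariance,

$$\langle c_{k\uparrow}^\dagger\psi_{k\uparrow}\rangle=3\sum_pv_{kp},\qquad v_{kp}=N^{-1/2}\langle c_{k\uparrow}^\dagger s_{k-p}c_{p\uparrow}\rangle=\overline{v_{pk}}.$$

For any set $\mathcal P$ of momenta, the vector $N^{-1/2}\sum_{p\in\mathcal P}s_{k-p}c_{p\uparrow}$ is orthogonal to $c_{k\uparrow}$. Because the $s_q$ commute, its squared norm is $N^{-1}\sum_{p\in\mathcal P}W_{k-p}$. Equation (13) also gives $\|[n(\mathcal L)-n(\varepsilon_k)]c_{k\uparrow}\|\le\min(1,Cg/|\varepsilon_k|)$. Hence, by Eq. (12),

$$\Big|\sum_{p\in\mathcal P}v_{kp}\Big|\le\min\Big(1,\frac{Cg}{|\varepsilon_k|}\Big)\Big(\frac1N\sum_{p\in\mathcal P}W_{k-p}\Big)^{1/2}. \tag{18}$$

Next I claim that, for $E\ge E'\ge g$,

$$\frac1{N^2}\sum_{|\varepsilon_k|\le E}\ \sum_{|\varepsilon_p|\le E'}W_{k-p}\le CEE'. \tag{19}$$

A shell of width $E\ge1/L$ contains at most $CNE$ momenta. For each $q=k-p$ in a small fixed neighborhood of $Q$, the two shells cross transversally and share at most $CNEE'$ momenta. Since $N^{-1}\sum_qW_q\le S^2$, these $q$ contribute at most $CEE'$.

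For the other $q$, apply Eq. (9) with $\eta=1$ to the spin marginal of $\rho$. By subadditivity of entropy, its excess free energy is at most that of $\rho$ with respect to $H_0$, namely $f(g)-gf'(g)-f(0)\le Cg$. Away from $Q$ we thus have $W_q\le C+X_q$, with $N^{-1}\sum X_q\le Cg$. These $q$ contribute at most $CEE'+CgE'$, which proves Eq. (19).

Now consider $N^{-1}\sum v_{kp}$ over the pairs with $|\varepsilon_k|\le\delta$. Using $v_{kp}=\overline{v_{pk}}$, treat as the first index in Eq. (18) whichever momentum has the larger $|\varepsilon|$. Sort that momentum into shells $E/2<|\varepsilon|\le E$ with $E=2^jg$, the innermost shell being $|\varepsilon|\le g$. The other momentum has $|\varepsilon|\le E'=\min(E,\delta)$. By Eqs. (18) and (19) and the Schwarz inequality, each shell contributes at most

$$C\,\frac gE\,\sqrt E\,\sqrt{EE'}=Cg\sqrt{E'}.$$

The total is at most $Cg\sqrt\delta\,(1+|\ln\delta|)$. Taking $\delta=\max_k|\varepsilon_k|$ proves the bound in Eq. (15). Taking $\delta\to0$ proves the limit.

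I next show that the excess energy is stored in a short-ranged dressing, which a Schrieffer–Wolff rotation [19] removes. Let $\alpha$ be a real odd polynomial, write $\mathrm{ad}\,X=[H_0,X]$, and put

$$Z=-i\alpha(\mathrm{ad})V,\qquad \rho'=e^{igZ}\rho\,e^{-igZ}.$$

The operator $Z$ is a Hermitian, translation-invariant sum of local terms. The rotation preserves entropy. Stationarity of $\rho$ gives $\langle[H_0,Z]\rangle=-g\langle[V,Z]\rangle$, so

$$\operatorname{Tr}(\rho'-\rho)H_0=-g^2\left\langle i[V,Z]-\tfrac12[Z,[H_0,Z]]\right\rangle+O(Ng^3). \tag{20}$$

Per site, the expectation on the right is local, and it converges to its value in the product state. There the spatial Fourier transform of the correlation function of the density of $V$ is continuous, and its value at zero momentum is given by Eq. (16). The limit is therefore

$$K_\alpha=\int(2\alpha-\omega\alpha^2)\,d\mu_V=K-\int\Big(\alpha(\omega)-\frac1\omega\Big)^2\omega\,d\mu_V. \tag{21}$$

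Odd polynomials are dense in $L^2(\omega\,d\mu_V)$, as one sees by extending the measure evenly to negative $\omega$. Since $K<\infty$, the function $1/\omega$ belongs to this space. Thus $K-K_\alpha$ can be made as small as we please.

Using subadditivity again, together with Eq. (15), the spin marginal of $\rho'$ obeys

$$0\le\frac{f_{\rm ex}(\rho')}{g^2}\le\frac{f(g)-gf'(g)-f(0)}{g^2}-K_\alpha+o(1)=\Lambda+K-K_\alpha+o(1). \tag{22}$$

Along a regular sequence, then, the undressed spins retain an arbitrarily small fraction of the energy $g^2$.

Equation (22) also shows that $\liminf\Lambda\ge0$ along every sequence. Part (d) follows from this in two steps.

Suppose first that $T/g^2\to0$. Let $e_0$ be the least energy per site of $H_0$ in infinite volume. Restrict $\langle\cdot\rangle_0$ to the $L\times L$ square, rotate it by $e^{-igZ}$, and use it as a trial state. The first-order terms vanish except at the boundary, so

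$$f(g)\le e_0-g^2K_\alpha+O(g^3+1/L).$$

On the other hand, $f(0)\ge e_0-C(T+1/L)$. With Eq. (15) this gives $\limsup\Lambda\le K-K_\alpha$ for every $\alpha$, and hence $\Lambda\to0$.

For general $T\to0$, note that

$$\Lambda=\frac12\,\frac d{d\ln g}\,\frac{f(0)-f(g)}{g^2}.$$

The function $f$ is concave and $f'(0)=0$, so by Eq. (15) the ratio being differentiated lies in $[0,C]$. The logarithmic average of $\Lambda$ over $[g_1,g_2]$ is thus $O(1/\ln(g_2/g_1))$. The negative part of $\Lambda$ tends to zero uniformly on these intervals, since otherwise some sequence would have $\liminf\Lambda<0$. Hence the average of $|\Lambda|$ tends to zero.

## The Spin-Density-Wave Precursor

I now take a regular sequence with $\theta<\infty$, and show that an electron sees a staggered field that is nearly uniform and nearly static.

Let $\varphi_x$ be a fixed smooth real bump function dilated to width $\ell$ and normalized so that $w_x=\varphi_x^2$ sums to one. Define

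$$\mathbf M=\sum_xw_x\mathbf u_x,\qquad U=\sum_xw_x\left\langle(m_x^3-M^3)^2\right\rangle.$$

Thus $U$ compares the moment on the large scale $\ell$ with the moment on the fixed scale $r$.

*One can choose $\ell\ll L$ with $g\ell\to\infty$ so that, for every $r$,*

$$\limsup U\le\theta/3+\epsilon_r,\qquad\text{where }\epsilon_r\to0\text{ as }r\to\infty. \tag{23}$$

First let $\ell=R/g$ with $R$ fixed. The rotation $e^{igZ}$ changes $\mathbf m_x$ and $\mathbf M$ by $O(g)$ in operator norm, so $U$ may be evaluated in $\rho'$. Let $W'_q$ be the structure factor of $\rho'$, let $b_r(q)$ be the form factor of the small square, and put $\hat w(q)=\sum_xw_xe^{iqx}$. Then

$$U=\frac1N\sum_qW'_{Q+q}\left[b_r^2\,(1-|\hat w|^2)+(1-b_r)^2|\hat w|^2\right]+O(g).$$

The second term in the bracket tends to zero uniformly in $q$. In the first, use $1-|\hat w|^2\le\min(1,C\ell^2q^2)$, insert Eq. (9), and recall that $\chi_{Q+q}=1/(Jq^2)+O(1)$. There are three contributions:

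- The thermal term gives at most $(1+\eta)^2(T/2\pi J)\ln\ell+O(T)$. Its upper limit is at most $(1+\eta)^2\theta/3$.
- The zero-point term gives, in the limit, at most $\epsilon_r=C\int b_r(q)^2|q|^{-1}d^2q$. This tends to zero as $r\to\infty$ by dominated convergence.
- The excess term gives at most $C\ell^2f_{\rm ex}(\rho')/\eta^2$. By Eq. (22), its upper limit is at most $CR^2(K-K_\alpha)/\eta^2$, with $C$ independent of $\alpha$.

Let $K_\alpha\to K$ and then $\eta\to0$. This gives Eq. (23) for each fixed $R$, with $\epsilon_r$ independent of $R$. A diagonal choice then allows $R$ to tend slowly to infinity.

The components of $\mathbf M$ commute with one another and with $\mathbf m_x$ up to $O(\ell^{-2})$. Those of $\mathbf m_x$ commute up to $O(r^{-2})$. Along a subsequence, the moments of $\mathbf M$ therefore converge to those of a classical random vector in the ball $|\mathbf M|\le S$. I define $\nu$ as the distribution of its length.

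Similarly, average the joint moments of $\mathbf m_x$ and $\mathbf M$ with the weights $w_x$, take the limit (2), and then let $r\to\infty$ along a subsequence. The result is a classical pair $(\mathbf m,\mathbf M)$. We showed earlier that $|\mathbf m|\ge m_*$ with probability one. By Eq. (23) and rotation invariance, the mean of $|\mathbf m-\mathbf M|^2$ is at most $\theta$. This proves Eq. (6).

Finally, $\mathbf M$ is slow. With $\dot{\mathbf M}=i[H,\mathbf M]$,

$$\langle\dot{\mathbf M}^2\rangle\le C/\ell^2=o(g^2). \tag{24}$$

To see this, let $\zeta$ be the spectral measure of the symmetrized autocorrelation of a Hermitian operator $X$. Then $\langle[X,[H,X]]\rangle=2\int\omega\tanh(\omega/2T)\,d\zeta$. For $T\le1$ one has $\omega^2\le C(\omega+\omega^3)\tanh(\omega/2T)$, and therefore

$$\langle\dot X^2\rangle\le C\left\langle[X,[H,X]]+[\dot X,[H,\dot X]]\right\rangle.$$

When $X$ is a component of $\mathbf M$, locality bounds both double commutators by $C\sum_xw_x^2\le C/\ell^2$.

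## Hot Quasiparticles and the Pseudogap

Put $k^{(1)}=k$ and $k^{(2)}=k+Q$, and form the spinors $a_j=\sum_x\varphi_xe^{-ik^{(j)}x}c_x$. Collect them in a four-component column $a$, and define

$$h(\mathbf M)=\begin{pmatrix}e_1&\boldsymbol\sigma\cdot\mathbf M\\ \boldsymbol\sigma\cdot\mathbf M&e_2\end{pmatrix}.$$

The central claim is that the hierarchy of equations of motion closes at low frequency.

*Let $p(\mathbf M)$ be a row of four polynomials, in any operator ordering. Let $\Psi$ be any sequence of vectors with $\|\Psi\|\le1$ and $\|\mathcal L\Psi\|=O(g)$. Then*

$$\limsup\left|\left(\Psi,\ g^{-1}\mathcal L(pa)-p\,h\,a\right)\right|\le2\sqrt{3\theta}\ \max_{|\mathbf M|\le S}|p|. \tag{25}$$

Call $X=\sum_x\varphi_xO_x$ a *packet* if each $O_x$ is odd in the fermions, uniformly bounded, and supported within a fixed distance of $x$. Distant terms anticommute, so $\{X^\dagger,X\}$, and hence $X$, is bounded in operator norm. The commutators of $X$ with $\mathbf M$ and $\dot{\mathbf M}$ are $O(1/\ell)$, since $\sum_x|\varphi_x|=O(\ell)$ and $w_x=O(\ell^{-2})$.

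Two estimates follow. If the $X_i$ are packets, or sums of packets multiplied by polynomials in $\mathbf M$, then

$$\Big\|\sum_ip_iX_i\Big\|^2\le\max|p|^2\sum_i\|X_i\|^2+o(1),\qquad \big\|[p_i,H]X_j\big\|=O(1/\ell). \tag{26}$$

For the first, apply the operator Schwarz inequality to each half of the anticommutator, moving $p_i$ through $X_i$ where necessary. Because the components of $\mathbf M$ commute in the limit, the operator norm of $\sum_ip_ip_i^\dagger$ is at most $\max|p|^2+o(1)$. For the second, note that each term contains one factor $\dot{\mathbf M}$. Move it to the far right in one half of the anticommutator and to the far left in the other, at a cost $O(1/\ell)$, and use Eq. (24).

Now split each spin as

$$\mathbf S_x=e^{iQx}\mathbf M+e^{iQx}(\mathbf m_x-\mathbf M)+\tilde{\mathbf S}_x,\qquad \tilde{\mathbf S}_x=\mathbf S_x-e^{iQx}\mathbf m_x.$$

The kinetic term acts on $a_j$ as $\varepsilon_{k^{(j)}}$, up to an error $O(1/\ell)=o(g)$ in operator norm. With $j'=3-j$, the equation of motion is therefore

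$$g^{-1}\mathcal La_j=(ha)_j+\sum_{\beta=1}^3\sigma^\beta Y_{j'}^\beta+y_j+o(1), \tag{27}$$

where

$$Y_j^\beta=\sum_x\varphi_xe^{-ik^{(j)}x}(m_x^\beta-M^\beta)c_x,\qquad y_j=\sum_x\varphi_xe^{-ik^{(j)}x}(\boldsymbol\sigma\cdot\tilde{\mathbf S}_x)c_x.$$

We have $\mathcal L(pa)=p\,\mathcal La+[p,H]a$, and the last term is $o(g)$ by Eq. (26). It remains to estimate the terms in $Y$ and $y$.

For fixed $\beta$, the coefficients $m_x^\beta-M^\beta$ all commute. Each of the four components of $Y^\beta$ therefore has squared norm exactly $U$. By Eq. (26), the three values of $\beta$ together contribute at most $6\sqrt U\max|p|+o(1)$.

The term in $y$ is not small, but it is fast. The structure factor of $\tilde{\mathbf S}$ is that of $\mathbf S$ multiplied by $[1-b_r(q-Q)]^2$, and this factor removes the atom at $Q$. The spectral measure of each component $y$ of $y_j$ thus converges to the measure $\tilde\mu$ given by Eq. (14) with this factor inserted. The formula now holds at the hot spot too, and $\tilde\mu$ has no atom at zero.

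Polynomials are dense in $L^2(\omega^2d\tilde\mu)$. For any $\epsilon>0$ there is therefore a polynomial $\Gamma$ with $\int|1-\omega\Gamma(\omega)|^2d\tilde\mu<\epsilon^2$. Write

$$y=\mathcal Ly'+y'',\qquad y'=\Gamma(\mathcal L)y.$$

Both $y'$ and $y''$ are packets, and $\limsup\|y''\|\le\epsilon$. Then

$$(\Psi,p_iy)=(\mathcal L\Psi,p_iy')-(\Psi,[p_i,H]y')+(\Psi,p_iy'').$$

The first term is $O(g)$ and the second is $O(1/\ell)$. The third is at most $\epsilon\max|p|+o(1)$. Since $\epsilon$ is arbitrary, $(\Psi,p_iy)\to0$ for every fixed $r$. Inserting Eq. (23) and letting $r\to\infty$ proves Eq. (25).

To obtain the Green's function, take $\Psi=(\bar z-\mathcal L/g)^{-1}a_{1\uparrow}$. It has $\|\Psi\|\le1/\operatorname{Im}z$ and $\|\mathcal L\Psi\|=O(g)$, and

$$(\Psi,(z-\mathcal L/g)\,pa)=(a_{1\uparrow},pa)=\langle p_{1\uparrow}(\mathbf M)\rangle+o(1).$$

The last step uses $\sum_xw_xe^{iQx}\to0$. Let $p$ approximate, uniformly on the ball, the first row of $(z-h)^{-1}$. That row has length at most $1/\operatorname{Im}z$, and its first entry is the integrand of Eq. (5). Moreover, $(\Psi,p(z-h)a)$ then approximates $(a_{1\uparrow},(z-\mathcal L/g)^{-1}a_{1\uparrow})$. Equation (25) thus gives Eq. (5) for this last quantity, which is $gG(k',gz)$ averaged over momenta with mean $|k'-k|=O(1/\ell)=o(g)$.

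This average over momenta can be removed. Consider

$$\mathcal G(k,t)=\int e^{-i\omega t}A_k(d\omega)=\sum_xe^{-ikx}\langle\{c_{x\uparrow}(t),c_{0\uparrow}^\dagger\}\rangle.$$

The Lieb–Robinson bound [20] limits the anticommutator to $Ce^{C|t|-|x|}$. The terms with $|x|>C(1+|t|)$ therefore sum to a function of $k$ with bounded value and gradient. The rest is a trigonometric polynomial of degree $O(1+|t|)$ that is bounded at the allowed momenta. When $1+|t|$ is less than a small multiple of $L$, Bernstein's inequality shows that this polynomial is bounded everywhere and has gradient $O(1+|t|)$. Hence

$$|\mathcal G(k',t)-\mathcal G(k,t)|\le C(1+|t|)\,|k'-k|.$$

For larger $|t|$ the same inequality is trivial, because distinct momenta differ by at least $2\pi/L$. A Laplace transform now gives $|gG(k',gz)-gG(k,gz)|\le C_z|k'-k|/g$, which completes part (b).

For part (c), set $e_1=e_2=0$, so that $h^2=|\mathbf M|^2$ on the ball. Let $\Pi$ be the spectral projection of $\mathcal L/g$ on $[-\lambda,\lambda]$, and put $\mathcal N(p)=\limsup\|\Pi\,pa\|$. Since $\|pa\|^2$ tends to the mean of $|p(\mathbf M)|^2$, the seminorm $\mathcal N$ extends to continuous rows $p$. Taking $\Psi$ in the range of $\Pi$ in Eq. (25) gives

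$$\mathcal N(ph)\le\lambda\,\mathcal N(p)+2\sqrt{3\theta}\,\max|p|.$$

Let $\lambda'=(\lambda+m_*)/2$, and suppose that $|p|\le1$ and that $p$ vanishes for $|\mathbf M|<\lambda'$. Applying the inequality to $ph^{-1},ph^{-2},\dots$ and summing the geometric series gives $\mathcal N(p)\le2\sqrt{3\theta}/(\lambda'-\lambda)$.

Now split the row $(1,0,0,0)$ with a continuous cutoff just above $|\mathbf M|=\lambda'$. Bound the inner part by Eq. (6) and Chebyshev's inequality. The result is

$$\limsup\|\Pi a_{1\uparrow}\|\le\frac{2\sqrt{3\theta}}{\lambda'-\lambda}+\frac{\sqrt\theta}{m_*-\lambda'}\le\frac{\sqrt{80\,\theta}}{m_*-\lambda}.$$

By the preceding estimate on $G$, the spectral measures of $\mathcal L/g$ in $a_{1\uparrow}$ and $c_{k\uparrow}$ have the same weak limit points. Applying the last bound to intervals slightly larger than $[-\lambda,\lambda]$ gives Eq. (7). This completes the proof of the theorem.

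## Fermi Surface Evolution and Vertex Corrections

For $\theta=0$, the limiting spectrum near a hot spot lies at the energies

$$\frac\omega g=\frac{e_1+e_2}2\pm\sqrt{\frac{(e_1-e_2)^2}4+m^2},\qquad m_*\le m\le S.$$

There is a gap around $\omega=0$ wherever $e_1e_2<m_*^2$, and this region contains the bare Fermi surface, $e_1=0$. The paramagnet therefore loses the hot parts of its Fermi surface and keeps the cold parts, as Ref. [1] proposed. At the hot spot the gap lies between $gm_*$ and $gS$. Neither bound depends on doping or temperature.

By Eq. (7), most of the weight is still expelled from the gap when $T$ is a small constant times $J/\ln(1/g)$. Up to the constant, this agrees with the familiar estimate that the correlation length, $\xi\sim e^{\mathrm{const}\cdot J/T}$, should exceed $1/g$. The ratio of this temperature to the gap diverges at weak coupling.

The theorem also provides a test of the standard approximations. For a sharp static peak at $Q$, the self-consistent one-loop theory, which omits vertex corrections, gives a semicircle with its maximum at $\omega=0$. Summing all diagrams for a static Gaussian field of infinite range [5,6] gives the form in Eq. (5), but with a Maxwell distribution for $\nu$, and hence weight arbitrarily close to $\omega=0$. Equation (6) excludes both as the limit of the present model at $\theta=0$. It supports instead the picture of a formed amplitude with a fluctuating direction [8].

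Several questions remain. The result is asymptotic and gives no rate of convergence. It concerns local moments with long magnetic correlations, so it does not settle the one-band problem or the regime $\xi\approx2$ lattice spacings discussed in Ref. [1]. I have also not shown that the gap disappears at large $\theta$.

Finally, the average over $\nu$ at $\theta=0$ and the exceptional couplings in part (d) have a common origin: the Heisenberg minimizer has not been proved unique. If it is unique, as is generally believed, then $K$ has a single value, and integrating Eq. (15) shows that every sequence is regular. The conditioning argument then gives $\nu=\delta_{m_*}$ at $\theta=0$, so that the hot spot spectrum consists of exactly two peaks, at $\omega=\pm gm_*$.
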